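# Monochromatic odd cycles of quadratic length, and an effective Bondy–Erdős theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $k$-edge-colouring of $K_{2^k+1}$ contains a monochromatic odd cycle of length $O(k^2)$. The best previous bound in this problem of Erdős and Graham was exponential in $k$. We use this to prove the Bondy–Erdős formula $R_k(C_n)=2^{k-1}(n-1)+1$ for all odd $n\ge 2^{C\log^2k}$. For general $k$, the formula was previously known only for $n$ beyond an ineffective threshold.

## 1. Introduction

The edges of $K_{2^k}$ can be covered by $k$ bipartite graphs, but those of $K_{2^k+1}$ cannot. Erdős and Graham [4] asked for the least $L(k)$ such that every $k$-edge-colouring of $K_{2^k+1}$ has a monochromatic odd cycle of length at most $L(k)$.

Day and Johnson [2] proved $L(k)\ge 2^{\Omega(\sqrt{\log k})}$. Girão and Hunter [5] proved $L(k)\le 2^k/k^{1-o(1)}$, and Janzer and Yip [6] improved this to $O(k^{3/2}2^{k/2})$. These are the best bounds recorded by Luo and Xu [11] in September 2026. Janzer and Yip also explain why their approach, through submultiplicative graph parameters, cannot go much below $2^{k/2}$. We obtain a polynomial bound.

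**Theorem 1.** *Let $G_1,\dots,G_k$ be graphs on a finite set $V$ whose union is complete. If no $G_i$ has an odd cycle of length at most $525k^2$, then $|V|\le2^k$. In particular, $L(k)\le525k^2$.*

The second subject of [2] is the conjecture, attributed to Bondy and Erdős [1], that the $k$-colour Ramsey number of $C_n$ is $2^{k-1}(n-1)+1$ for odd $n>3$. Jenssen and Skokan [7] proved it for fixed $k$ and sufficiently large $n$. Their proof uses regularity and compactness and, as they note, gives no effective bound on $n$. Some lower bound is necessary: the colourings of [2] disprove the formula for $n\le 2^{c\sqrt{\log k}}$, and for fixed $n$ the Ramsey number is even superexponential in $k$ [14]. We show that a quasipolynomial bound suffices.

**Theorem 2.** *There is an absolute constant $C$ such that, for all $k\ge2$ and all odd $n\ge2^{C\log^2k}$,*
$$R_k(C_n)=2^{k-1}(n-1)+1.$$

In the Day–Johnson colourings, each colour class maps homomorphically to a long odd cycle. For such colourings we get a linear bound.

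**Theorem 3.** *Let $g\ge60k+9$ be odd. If $G_1,\dots,G_k$ are graphs on $V$ whose union is complete, and each has a homomorphism to $C_g$, then $|V|\le2^k$. Equivalently, the $k$th strong power of the complement of $C_g$ has independence number $2^k$.*

We do not improve the lower bound on $L(k)$, and its order of growth remains open.

**Method and credit.** Like Janzer and Yip, we tensor orthogonal representations, an idea of Lovász [9]. They must make a product of real numbers smaller than $2^k+1$, which requires exponential accuracy. We instead count dimensions, in the spirit of Haemers' rank bound. We construct mutually orthogonal subspaces of a common dimension $d$, one per vertex, and show that their sum projects injectively to a space of dimension exactly $2^kd$. This requires accuracy only about $1/k$ per colour.

The construction uses wide colourings (see [13]), the standard ball-growing argument, and anticommuting matrices as in Tsirelson's work on quantum correlations. In the proof of Theorem 2, the labelling by binary vectors and the use of the Erdős–Gallai theorem follow [7, 10].

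Logarithms are to base 2. We often use the fact that a closed odd walk contains an odd cycle of no greater length.

## 2. Proofs of Theorems 1 and 3

Call a vertex set *$\ell$-wide* if no odd walk of length at most $\ell$ has both ends in it. The two ends may coincide.

**Lemma 4.** *Let $r\ge1$ be an integer. Let $A_1,\dots,A_m$ be $(2r+3)$-wide sets covering a graph $G$, and put $c(x)=\min\{j:x\in A_j\}$. There are an integer $d\ge1$, a finite set $\mathcal E$, and linear isometries*
$$\Phi_x:\mathbb R^d\to\mathbb R^{2d}\oplus\bigoplus_{e\in\mathcal E}\mathbb R^d\qquad(x\in V(G))$$
*with the following properties. Here $\Pi_e$ is the projection onto the summand indexed by $e$, and $\|\cdot\|$ is the operator norm.*

*(a) $\Phi_x^{\mathsf T}\Phi_y=0$ for every edge $xy$.*

*(b) For each $e$, the set $\{x:\Pi_e\Phi_x\ne0\}$ is a union of two independent sets.*

*(c) $\sum_e\|\Pi_e\Phi_x\|^2\le\pi c(x)/(2r)$ for every $x$.*

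**Proof.** *Step 1: nearly opposite unit vectors.* Put $h_j(x)=\operatorname{dist}(x,A_j)$, possibly infinite. Along an edge, $h_j$ changes by at most one. By wideness, the set $\{x:h_j(x)=h\}$ is independent for $h\le r+1$.

Let $\eta=\pi/(2r)$. Put $t_0=0$ and $t_h=(h-1)\eta$ for $1\le h\le r+1$. For $h\le r+1$ define
$$a_h=(-1)^h\cos t_h,\qquad b_h=\sin t_h.$$
For larger $h$, including $\infty$, put $a_h=0$ and $b_h=1$.

Let $f_1,\dots,f_{m+1}$ be the standard basis of $\mathbb R^{m+1}$. Define unit vectors recursively by
$$u_{m+1}(x)=f_{m+1},\qquad u_j(x)=a_{h_j(x)}f_j+b_{h_j(x)}u_{j+1}(x).$$
Also set
$$p_j(x)=\prod_{l<j}b_{h_l(x)},\qquad w_{j,h,h'}(y)=(a_h+a_{h'})f_j+(b_{h'}-b_h)u_{j+1}(y).$$
For $h=h_j(x)$ and $h'=h_j(y)$ we have
$$u_j(x)+u_j(y)=w_{j,h,h'}(y)+b_h\big(u_{j+1}(x)+u_{j+1}(y)\big).$$
Iterating, and using $p_{m+1}(x)=0$, gives
$$u_1(x)+u_1(y)=\sum_{j=1}^m p_j(x)\,w_{j,h_j(x),h_j(y)}(y).$$

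Suppose $xy$ is an edge. Since $b_0=b_1=0$, we have $p_j(x)=0$ for $j>\min(c(x),c(y))$. Also $w_{j,h,h'}=0$ if $\{h,h'\}=\{0,1\}$ or if $h,h'\ge r+1$.

Accordingly, let $\mathcal E$ be the set of triples $e=(j,h,h')$ with $1\le j\le m$, $1\le h,h'\le r+1$ and $|h-h'|=1$. Put
$$B_e=\{x:h_j(x)=h,\ c(x)\ge j\},\qquad B'_e=\{x:h_j(x)=h',\ c(x)\ge j\}.$$
These are disjoint independent sets, and each $x$ lies in $B_e\cup B'_e$ for at most $4c(x)$ triples $e$. For every edge $xy$,
$$u_1(x)+u_1(y)=\sum_{e:\,x\in B_e,\ y\in B'_e}p_j(x)w_e(y).\tag{1}$$
Since $f_j\perp u_{j+1}(y)$, we also have
$$|w_e(y)|^2=(\cos t_h-\cos t_{h'})^2+(\sin t_h-\sin t_{h'})^2\le\eta^2.$$

*Step 2: exactly orthogonal subspaces.* Let $d=2^{m+1}$. For $1\le j\le m+1$ put
$$\gamma_j=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(j-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes I_2^{\otimes(m+1-j)}.$$
These symmetric matrices anticommute and square to $I$. Hence $\gamma(v)=\sum_jv_j\gamma_j$ satisfies $\gamma(v)^2=|v|^2I$. Put $U_x=\gamma(u_1(x))$ and
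$$W_{e,x}=\begin{cases}\sqrt{\eta/2}\;p_j(x)U_x&\text{if }x\in B_e,\\ -\gamma(w_e(x))/\sqrt{2\eta}&\text{if }x\in B'_e,\\ 0&\text{otherwise.}\end{cases}$$
Each $W_{e,x}^{\mathsf T}W_{e,x}$ is a scalar multiple of $I$, with scalar at most $\eta/2$. For an edge $xy$, applying (1) to both $(x,y)$ and $(y,x)$ gives
$$\sum_eW_{e,x}^{\mathsf T}W_{e,y}=-\tfrac12U_x(U_x+U_y)-\tfrac12(U_x+U_y)U_y=-(I+U_xU_y).$$
Therefore the maps $\xi\mapsto\big(\xi,\,U_x\xi,\,(W_{e,x}\xi)_e\big)$ have orthogonal images for adjacent vertices. Each is an isometry multiplied by a scalar that is at least $\sqrt2$. Let $\Phi_x$ be that isometry. Then (a) and (b) hold, and the sum in (c) is at most $\frac12\cdot4c(x)\cdot\eta/2=c(x)\eta$. ∎

**Proposition 5.** *Let $G_1,\dots,G_k$ be graphs on $V$ whose union is complete. Suppose each $G_i$ has a cover as in Lemma 4, with index function $c_i$. If $\sum_ic_i(x)<r/\pi$ for every $x\in V$, then $|V|\le2^k$.*

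**Proof.** Apply Lemma 4 to each $G_i$, obtaining $d_i$ and $\Phi_{i,x}$. Put $d=\prod_id_i$ and $\Psi_x=\bigotimes_i\Phi_{i,x}$. By (a), the isometries $\Psi_x$ have pairwise orthogonal images, each of dimension $d$.

Let $\Pi$ be the projection onto $\bigotimes_i\mathbb R^{2d_i}$. It has rank $2^kd$. If $|V|>2^k$, there is therefore a nonzero vector
$$\psi=\sum_x\psi_x,\qquad \psi_x\in\operatorname{im}\Psi_x,\qquad \Pi\psi=0.$$
Let $\Pi_{i,e}$ act as $\Pi_e$ on the $i$th tensor factor and as the identity on the others. Every coordinate is retained by $\Pi$ or by some $\Pi_{i,e}$, so
$$|\psi|^2\le\sum_{i,e}|\Pi_{i,e}\psi|^2.\tag{2}$$

Fix $i$ and $e$. If distinct $x,y$ are nonadjacent in $G_i$, they are adjacent in some other $G_j$. Then $\Pi_{i,e}\psi_x\perp\Pi_{i,e}\psi_y$, because $\Pi_{i,e}$ does not affect the $j$th factor. By (b), the nonzero vectors $\Pi_{i,e}\psi_x$ thus split into two families, each pairwise orthogonal. Hence
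$$|\Pi_{i,e}\psi|^2\le2\sum_x|\Pi_{i,e}\psi_x|^2\le2\sum_x\|\Pi_e\Phi_{i,x}\|^2|\psi_x|^2.$$
Substituting into (2) and using (c),
$$|\psi|^2\le\sum_x\frac\pi r\Big(\sum_ic_i(x)\Big)|\psi_x|^2<\sum_x|\psi_x|^2=|\psi|^2,$$
a contradiction. ∎

**Lemma 6 (ball growing).** *Let $U$ be a set of at most $N$ vertices of a graph $G$, with positive weights $\mu$. Let $0<\varepsilon\le1$ and $\ell\ge1$. There are disjoint subsets of $U$, called clusters, of total weight at least $\mu(U)/(1+\varepsilon)$ and at pairwise distance greater than $\ell$. Each cluster has a centre within distance $\ell\log N/\varepsilon$ of all its vertices. Distances are measured in $G$.*

**Proof.** Choose $v\in U$ of maximum weight, and let $U_t$ be the set of vertices of $U$ within distance $t\ell$ of $v$. Take the least $t\ge0$ with $\mu(U_{t+1})\le(1+\varepsilon)\mu(U_t)$. Then $(1+\varepsilon)^t\le N$, so $t\le\log N/\varepsilon$. Make $U_t$ a cluster, remove $U_{t+1}$ from $U$, and repeat. ∎

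We split each cluster into two *sides* by the parity of the distance to its centre.

**Proof of Theorem 1.** Suppose otherwise, and restrict to $|V|=2^k+1$. Put $r=51k$ and $\ell=2r+3$.

Given nonnegative weights on $V$, apply Lemma 6 to their support in $G_i$, with $\varepsilon=1$. Let $A$ be the union of the heavier sides of the clusters. It carries at least a quarter of the weight. It is also $\ell$-wide. Indeed, an odd walk of length at most $\ell$ with ends in $A$ would have both ends in the same side of one cluster. This would give a closed odd walk of length at most $\ell(2k+3)\le525k^2$.

By the minimax theorem, there is a random $\ell$-wide set in $G_i$ containing each vertex with probability at least $1/4$. Sample independent copies until they cover $V$, independently for each $i$. The resulting indices satisfy
$$\mathbb E\,(8/7)^{c_i(x)}\le\sum_{t\ge1}\tfrac14(3/4)^{t-1}(8/7)^t=2.$$
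Since $(8/7)^{16}>8$, Markov's inequality gives $\mathbb P\big(\sum_ic_i(x)\ge16k\big)<4^{-k}$. So with positive probability $\sum_ic_i(x)<16k<r/\pi$ for every $x$. This contradicts Proposition 5. ∎

**Proof of Theorem 3.** List the vertices of $C_g$ as $0,2,4,\dots,2(g-1)$ modulo $g$. Cut the list into three intervals of at most $\lceil g/3\rceil$ terms. Two vertices of one interval differ by $2t$ with $0\le t<g/3$, so an odd walk between them has length at least $g-2t>20k+3$. The preimages of the intervals are therefore $(20k+3)$-wide in each $G_i$. Apply Proposition 5 with $r=10k$ and $c_i\le3$. ∎

## 3. Edges on short odd cycles

Write $P_n$ for the path on $n$ vertices. The next lemma is what allows us to avoid the regularity lemma.

**Lemma 7.** *There is an absolute constant $C_0$ with the following property. Let $s\ge3$ and $N\ge2$ be integers, let $0<\varepsilon\le1/2$, and let $n\ge(s\log N/\varepsilon)^{C_0}$. Let $G$ be a $C_n$-free graph on $N$ vertices, and let $X\subseteq V(G)$. Let $F$ consist of the edges of $G[X]$ that lie on an odd cycle of $G$ of length at most $s$. Then $F$ can be made $P_n$-free by deleting at most $\varepsilon|X|$ vertices and at most $\varepsilon n|X|$ further edges.*

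**Proof.** Put
$$t=5s+4,\qquad D=\lceil4t\log N/\varepsilon\rceil+1,\qquad p=\frac{\varepsilon}{4t(D+1+s)}.$$
Starting from $F$, perform $t$ rounds of the following steps in the current graph.

1. Choose a set $R$ of at most $2p|X|$ vertices such that at most $2|X|/p$ edges are incident with vertices having no neighbour in $R$. A $p$-random set works with positive probability, by Markov's inequality and the bound $d(1-p)^d\le1/p$.
2. Apply Lemma 6 with unit weights, $\ell=2$ and error $\varepsilon/(2t)$. No vertex has neighbours in two clusters.
3. For each cluster $B$ and each $z\in R$ with a neighbour in $B$, choose a shortest path from $z$ to the centre of $B$. It has length at most $D$. Let $T_B$ be the union of these paths.
4. Delete the edges counted in step 1, the vertices outside the clusters, and the vertices of all the $T_B$.

After a round, each component containing an edge lies in one cluster $B$, and each of its vertices had a neighbour in $R\cap T_B$.

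Finally, consider each cluster of the last round that still contains an edge. There are at most $2p|X|$ such clusters. For each, choose one such edge and an odd cycle of $G$ through it of length at most $s$. Delete the vertices of all these cycles.

In total we have deleted at most $\varepsilon|X|$ vertices and at most $2t|X|/p\le\varepsilon n|X|$ further edges. Suppose a path $P=w_1\dots w_n$ remains. We construct a $C_n$.

Let $T_a$ be the graph $T_B$ for the cluster containing $P$ in round $a$. Let $uv$ and $O$ be the edge and odd cycle chosen for the last of these clusters. The $T_a$ are connected, pairwise disjoint and disjoint from $P$, and $O$ is disjoint from $P$. For $a<t$, every vertex of $P$, of $\{u,v\}$, and of every $T_b$ with $b>a$ has a neighbour in $T_a$. This is because all these vertices lie in the component of $P$ after round $a$.

Choose $4s+3$ of $T_1,\dots,T_{t-1}$ that avoid $O$. Call the earliest $s+2$ of them *links*. Call the last one $T_*$, and let $\rho$ be its centre.

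Split the last $2s$ vertices of $P$ into $s$ pairs. Join each pair by three internally disjoint paths, using each of the other $3s$ chosen graphs once. Two of the three paths have the same parity, so we obtain $s$ disjoint even cycles of length $O(D)$. On each cycle choose two vertices whose two arcs differ in length by 2.

Using the links, form a path that starts at $\rho$, traverses one arc of each even cycle, goes from $u$ to $v$ along $O$, and ends at $w_1$. Let $\lambda=O(sD)$ be its length when all the shorter arcs are used. By switching arcs we obtain the lengths $\lambda+2i$ and $\lambda+|O|-2+2i$ for $0\le i\le s$. These include every integer in $[\lambda+s,\lambda+2s]$.

For $b\le n-2s$, choose a neighbour $z_b$ of $w_b$ in the set $R$ of the round of $T_*$. Let $f(b)$ be the length of the path $w_1\dots w_bz_b$ followed by the chosen shortest path from $z_b$ to $\rho$. The vertices $z_b$ and $z_{b+1}$ were at distance at most 3 in that round, so $f(b+1)\le f(b)+4$. Also $f(1)\le D+1$ and $f(n-2s)\ge n-2s$.

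The first $b$ with $f(b)\ge n-\lambda-2s$ therefore satisfies $n-f(b)\in[\lambda+2s-3,\lambda+2s]$. The two paths between $w_1$ and $\rho$ can thus be chosen to form a $C_n$, a contradiction. ∎

## 4. Proof of Theorem 2

We use three classical results.

* **Erdős–Gallai [3].** A $P_n$-free graph on $v$ vertices has at most $(n-2)v/2$ edges.
* **Kopylov [8].** For odd $n\ge5$, a connected $P_n$-free graph on $v\ge n$ vertices has at most
$$\max\left\{\binom{n-2}2+v-n+2,\ \binom{(n+1)/2}2+\frac{n-3}2\Big(v-\frac{n+1}2\Big)\right\}$$
edges. This is at most $\max\{n^2/2+v,\ nv/2-n^2/8\}$.
* **Pósa [12].** A graph on $n\ge3$ vertices is Hamiltonian if, for every integer $1\le t<n/2$, fewer than $t$ vertices have degree at most $t$.

The lower bound in Theorem 2 is the usual construction [4]: start with a monochromatic $K_{n-1}$, and repeatedly join two copies in a new colour.

For the upper bound, let $N=2^{k-1}(n-1)+1$. Suppose $K_N$ is $k$-coloured with no monochromatic $C_n$. Put
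$$\alpha=\frac1{10^4k},\qquad\delta=\frac{\alpha^2}{300},\qquad\theta=\frac{\delta^2}{7(k+1)^3},\qquad\varepsilon=\theta^2.$$
The reciprocals of these parameters are $k^{O(1)}$. For large $C$, the number $n$ exceeds any prescribed fixed power of $k\log N$. We use this without further comment.

We first remove a maximal family of near-cliques resembling those of the extremal colouring. Theorem 1 then limits the number of binary labels available to the remaining vertices. A second-moment estimate shows that those vertices contain one more such near-clique, contradicting maximality.

### 4.1 Cells

For an edge $e$, let $g(e)$ be the length of a shortest monochromatic odd cycle through $e$, or $\infty$ if there is none. Call $e$ *safe* if $g(e)>n/20$.

**Fact A.** *If $e$ and $f$ lie on a monochromatic cycle of length $d$, then $g(f)\le g(e)+d$.*

Indeed, let $O$ be a shortest monochromatic odd cycle through $e$. If $f\notin O$, the given cycle contains a path through $f$ that meets $O$ only in its two distinct ends. One of the two arcs of $O$ completes this path to an odd cycle.

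**Fact B.** *Let $0<\beta\le0.05$. Suppose $Q$ is nonempty, $|Q|\le(1+\beta)n$, and $Q$ induces minimum degree at least $(1-\beta)n$ in colour $i$. Then fewer than $n$ vertices have more than $\beta n$ colour-$i$ neighbours in $Q$. In particular $|Q|<n$, and fewer than $\beta n$ such vertices lie outside $Q$.*

Otherwise choose $n$ such vertices, taking as many as possible from $Q$. In colour $i$ they induce a graph with all degrees above $\beta n$, in which fewer than $\beta n$ vertices have degree below $(1-2\beta)n$. Pósa's theorem gives a $C_n$.

A *cell* of colour $i=i(Q)$ is a set $Q$ such that:

* $Q$ satisfies the hypotheses of Fact B with $\beta=0.05$;
* for each $j\ne i$, any two vertices of $Q$ have at least $0.6n$ common colour-$j$ neighbours outside $Q$.

Let $Q^+\supseteq Q$ be the set of vertices with more than $0.05n$ colour-$i$ neighbours in $Q$. Then $|Q^+|\le n-1$.

For $j\ne i(Q)$, say that $x\notin Q$ is *$j$-tied* to $Q$ if it sends at least two colour-$j$ edges to $Q$. Every vertex outside $Q^+$ is $j$-tied to $Q$ for some $j$.

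**Fact C.** *If $x$ is $j$-tied to $Q$, its colour-$j$ edges to $Q$ are safe.*

Let $xa,xb$ be two such edges, and suppose $xa$ lies on a monochromatic odd cycle $O$ of length at most $n/20$. Then there is an odd $a$–$b$ path of length at most $n/20$ in colour $j$. It is an arc of $O$ if $b\in O$, and is $O-xa+xb$ otherwise. Complete it greedily to a $C_n$, alternating between unused vertices of $Q$ and unused common neighbours outside $Q$. This is possible because $n/20+1+n/2<0.6n$, and gives a contradiction.

Consequently, for $j\ne i(Q)$, any two vertices of $Q$ are joined by a path of two safe colour-$j$ edges. A vertex that is $j$-tied to $Q$ is joined to each vertex of $Q$ by an odd walk of at most three safe colour-$j$ edges.

Choose cells $Q_1,\dots,Q_m$ greedily, each disjoint from all earlier sets $Q_a^+$, until
$$X_0=V(K_N)\setminus\bigcup_aQ_a^+$$
contains no cell. Then
$$|X_0|>(2^{k-1}-m)(n-1).\tag{3}$$

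**Fact D.** *For any two chosen cells $Q,Q'$, there is a colour $j\notin\{i(Q),i(Q')\}$ in which every vertex of $Q$ is joined to every vertex of $Q'$ by an odd walk of at most five safe edges.*

Suppose $Q$ was chosen first. There are at least $0.9n^2$ edges between the cells. At most $0.05n^2$ have colour $i(Q)$, and by Fact B at most $0.1n^2$ have colour $i(Q')$. So some vertex of $Q'$ is $j$-tied to $Q$ for some $j\notin\{i(Q),i(Q')\}$, which suffices.

### 4.2 Labels

Put
$$\ell=2625k^2,\qquad D=\lceil2k\ell\log N/\varepsilon\rceil,\qquad M=\lceil k/\varepsilon\rceil.$$
Apply Lemma 7 to $X_0$ in each colour, with length bound $(M+1)(D+2)$ and error $\varepsilon/k$. Call the further edges deleted in these applications *exceptional*.

The remaining $P_n$-free graphs have at most $kn|X_0|/2$ edges in total. So there is $s=a(D+2)$, with $2\le a\le M+1$, such that at most $\varepsilon n|X_0|$ of their edges satisfy $s-D-2<g(e)\le s$. Declare these edges exceptional too.

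Let $\Gamma_j$ be the graph of all colour-$j$ edges of $K_N$ with $g(e)>s$. It contains all safe colour-$j$ edges and has no odd cycle of length at most $s$. Apply Lemma 6 in $\Gamma_j$ to $X_0$, with unit weights, distance $\ell$ and error $\varepsilon/k$. This gives the *$j$-clusters* and their sides.

Obtain $X$ from $X_0$ by removing all vertices lost in these applications of Lemmas 6 and 7, and all vertices incident with more than $\theta n$ exceptional edges. Then
$$|X|\ge(1-2\varepsilon-4\theta)|X_0|\ge(1-6\theta)|X_0|.$$
Restrict the clusters to $X$. Let $F_j$ be the graph of nonexceptional colour-$j$ edges within $X$ that are not in $\Gamma_j$. It is $P_n$-free, and its edges satisfy $g(e)\le s-D-2$. Put $F=\bigcup_jF_j$.

**Fact E.** *Each vertex has at most one $F_j$-neighbour in each $j$-cluster.*

Suppose $za,zb\in F_j$, with $a\ne b$ in one $j$-cluster. Take an $a$–$b$ path in $\Gamma_j$ of length at most $D$. If it passes through $z$, close its $a$–$z$ segment with $za$. Otherwise close the whole path with $za$ and $zb$. Either way, $za$ and an edge of $\Gamma_j$ lie on a cycle of length at most $D+2$. This contradicts Fact A.

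Independently for each $j$ and each $j$-cluster, assign the bits 0 and 1 to its two sides in random order. Each $x\in X$ receives a *label* $\sigma(x)\in\{0,1\}^k$. Distinct $j$-clusters are at distance greater than $\ell$, and $D+\ell\le s$. Hence:

$(*)$ *Every $\Gamma_j$-walk of length at most $\ell$ between $x,y\in X$ has parity $\sigma_j(x)+\sigma_j(y)$.*

In particular, a colour-$j$ edge whose ends have the same $j$th bit is exceptional or belongs to $F_j$. By Erdős–Gallai, each *fibre* $X_\tau=\sigma^{-1}(\tau)$ therefore satisfies
$$|X_\tau|\le(k+1)n.\tag{4}$$

Say that $\tau\in\{0,1\}^k$ is *$j$-tied* to a cell $Q$ if some $x\in X$ with $\sigma_j(x)=\tau_j$ is $j$-tied to $Q$. Let $\Lambda$ be the set of $\tau$ that are tied, in some colour, to each chosen cell. It contains the label of every vertex of $X$.

**Claim 1.** *For every choice of the bits, $|\Lambda|+2m\le2^k$.*

**Proof.** Define graphs $H_j$ on $\Lambda\cup\{Q_1,\dots,Q_m\}$ as follows. Join two labels if their $j$th bits differ. Join a label to a cell if it is $j$-tied to it. Join two cells if $j$ is as in Fact D. The union of the $H_j$ is complete, and each cell $Q$ is isolated in $H_{i(Q)}$.

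We show that every cycle in $H_j$ of length at most $525k^2$ is even. Fix a representative vertex in each cell. If the cycle contains only cells, it lifts to a closed $\Gamma_j$-walk of the same parity and of length at most $\ell$. So it is even.

Otherwise, cut the cycle at its labels. A segment from $\tau$ to $\tau'$ has parity $\tau_j+\tau'_j$. For a single edge this holds by definition. Any longer segment lifts to a $\Gamma_j$-walk of the same parity to which $(*)$ applies. Summing over the segments shows that the cycle is even.

Now replace each cell $Q$ by two twins, joined to each other only in $H_{i(Q)}$. This creates no odd cycle of length at most $525k^2$, and the union remains complete. Apply Theorem 1. ∎

By (3) and Claim 1, $|X_0|>|\Lambda|(n-1)/2$. So $X$ and $\Lambda$ are nonempty, and for every choice of the bits
$$|X|\ge(1-7\theta)|\Lambda|n/2.\tag{5}$$

### 4.3 The second moment

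Say that $x,y\in X$ *agree in colour $j$* if they lie on the same side of the same $j$-cluster. Let $T(xy)$ be the set of colours in which they do not agree. Then
$$\mathbb P(\sigma(x)=\sigma(y))\le2^{-|T(xy)|}.$$
Call $2^{-|T(xy)|}$ the *weight* of $xy$.

Put $\omega=\lceil\log(k/\theta)\rceil=O(\log k)$. Let $F'_j$ consist of the edges of $F_j$ with $|T(xy)|\le\omega$, and put $F'=\bigcup_jF'_j$. By Erdős–Gallai, every subgraph of $F'_j$ on $v$ vertices has at most $(n-1)v/2$ edges. By Hall's theorem we can therefore orient $F'_j$ with all outdegrees at most $(n-1)/2$.

Let $S(x)$ be the set of colours in which $x$ has outdegree at least $\theta n/k$. Call an arc $x\to y$ *regular* if its colour lies in $S(x)$ and
$$S(x)\cup S(y)\subseteq T(xy).$$
None of these notions depends on the random bits.

**Claim 2.** *The edges of $F$ that are not regular arcs have total weight at most $3\theta n|X|$.*

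**Proof.** The edges of $F\setminus F'$ have total weight at most $2^{-\omega}kn|X|\le\theta n|X|$. At most $\theta n|X|$ arcs $x\to y$ have a colour outside $S(x)$.

It remains to count edges $xy\in F'$ with an end $x$ and a colour $j\in S(x)\setminus T(xy)$. Each gives at least $\theta n/k$ quadruples $(j,x,y,z)$ in which $xy\in F'$, $xz\in F'_j$, and $x,y$ agree in colour $j$.

In such a quadruple, $x$ is determined by $j,y,z$, by Fact E. Also $|T(yz)|\le2\omega$. So, for any fixed choice of the bits, $\sigma(y)$ is within Hamming distance $2\omega$ of $\sigma(z)$. By (4), there are at most $k|X|(k+1)^{2\omega+1}n$ quadruples.

The number of edges in question is thus at most $(k+1)^{2\omega+3}|X|/\theta$. This is at most $\theta n|X|$ because $n\ge2^{C\log^2k}$. ∎

This is the only step that needs $n$ to be superpolynomial in $k$.

Let $\varphi(x)$ be the total weight of the regular arcs leaving $x$. Then
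$$\varphi(x)\le|S(x)|\,2^{-|S(x)|}\,\frac n2\le\frac n4.\tag{6}$$
Put $\Delta=\sum_{x\in X}(n/4-\varphi(x))\ge0$. Every edge within a fibre is exceptional or lies in $F$, so Claim 2 gives
$$\mathbb E\sum_\tau|X_\tau|^2\le|X|+7\theta n|X|+2\sum_x\varphi(x)\le\big(\tfrac12+8\theta\big)n|X|-2\Delta.$$
Fix bits for which the sum is at most this bound. Expanding the square and using (5), we obtain
$$\sum_{\tau\in\Lambda}\left[\Big(|X_\tau|-\frac n2\Big)^2+\sum_{x\in X_\tau}\Big(\frac n4-\varphi(x)\Big)\right]\le6\theta n^2|\Lambda|.$$

At most $6\theta|\Lambda|/\delta^2$ of the summands exceed $\delta^2n^2$. Since $6\theta(k+1)^3<\delta^2$, there is $\tau_0\in\Lambda$ with no such label within Hamming distance 3.

Call $x$ *full* if $\varphi(x)\ge(1/4-\delta)n$. Every $\tau\in\Lambda$ within distance 3 of $\tau_0$ then satisfies
$$\big||X_\tau|-n/2\big|\le\delta n,\quad\text{and at most $\delta n$ vertices of $X_\tau$ are not full.}\tag{7}$$
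Labels outside $\Lambda$ have empty fibres.

### 4.4 Finding another cell

Let $x$ be full. By (6), $|S(x)|\in\{1,2\}$. For $j\in S(x)$, let $d_j$ count the regular colour-$j$ arcs $x\to y$ with $T(xy)=S(x)$. Every other regular arc leaving $x$ has weight at most $2^{-|S(x)|-1}$. Hence
$$\varphi(x)\le\frac n4-\frac18\sum_{j\in S(x)}\Big(\frac n2-d_j\Big),$$
and so $d_j\ge(1/2-8\delta)n$ for each $j\in S(x)$.

Choose a full vertex $x_0\in X_{\tau_0}$. Let $W$ be the set of vertices agreeing with $x_0$ in all colours outside $S(x_0)$. By (7), at most $4\delta n$ vertices of $W$ are not full.

Among full vertices $x_1\in W$ with $S(x_1)\subseteq S(x_0)$, choose one with $S=S(x_1)$ minimal. Let $Y$ be the set of full vertices $y$ that have $S(y)=S$ and agree with $x_1$ outside $S$.

Suppose $y\in Y$ and $y\to y'$ is regular with $T(yy')=S$. Then $y'\in W$ and $S(y')\subseteq S$. If $y'$ is full, minimality gives $y'\in Y$. Therefore, for each $j\in S$,
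$$F'_j[Y]\text{ has minimum outdegree at least }(1/2-12\delta)n.\tag{8}$$
Also $|Y|\le2^{|S|}(1/2+\delta)n$, by (7).

**The case $|S|=2$ is impossible.** Here $|Y|\le2.1n$. By (8), every component of either graph $F'_j[Y]$, $j\in S$, has average degree at least $0.99n$. By Kopylov's theorem it has at most $1.05n$ vertices, and hence at most $0.032n^2$ nonadjacent pairs.

Each of the two graphs has at most two components. So some component of the first meets some component of the second in at least $0.49n$ vertices. This intersection contains more than $0.1n^2$ pairs, each nonadjacent in at least one of the two graphs. This is a contradiction.

**The case $S=\{i\}$.** By (8), the average over $y\in Y$ of $|Y|-\deg_{F'_i[Y]}(y)$ is at most $26\delta n$. Delete the vertices for which this quantity exceeds $\alpha n/3$. There are at most $80\delta n/\alpha\le0.27\alpha n$ of them. The remaining set $Y'$ has minimum colour-$i$ degree at least $(1-\alpha)n$.

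Apply Fact B with $\beta=\alpha$. It shows that $|Y'|<n$, and that for any set $Z$ disjoint from $Y'$ with $|Z|\le2n$,
$$\text{at most $3\alpha n^2$ edges between $Y'$ and $Z$ have colour $i$.}\tag{9}$$

**Claim 3.** *For each $j\ne i$ there is a set $Z$, disjoint from $Y'$ and of size at least $0.95n$, such that all but $100\alpha n$ vertices of $Y'$ send at most $0.1n$ edges of colours other than $j$ to $Z$.*

**Proof.** The labels of $Y'$ coincide outside coordinate $i$. Let $\tau,\tau'$ be the two labels obtained by flipping coordinate $j$ and giving coordinate $i$ either value. Both are within distance 3 of $\tau_0$.

Suppose first that $\tau,\tau'\in\Lambda$. Take $Z=X_\tau\cup X_{\tau'}$. By (7), its size is within $2\delta n$ of $n$. For $h\notin\{i,j\}$, all vertices of $Y'\cup Z$ have the same $h$th bit. So each colour-$h$ edge between $Y'$ and $Z$ is exceptional or lies in $F_h$. Since $Y'$ lies in one $h$-cluster, Fact E allows at most $|Z|$ such edges in $F_h$.

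Together with (9), this shows that at most $3\alpha n^2+2kn+\theta n^2\le4\alpha n^2$ edges between $Y'$ and $Z$ have colour other than $j$. The claim follows in this case.

Now suppose, say, that $\tau\notin\Lambda$. Then $\tau$ is not tied in any colour to some chosen cell $Q$. Take $Z=Q$. For $h\notin\{i,j,i(Q)\}$, each $y\in Y'$ has $\sigma_h(y)=\tau_h$, and so sends at most one colour-$h$ edge to $Q$. It sends at most $0.05n$ edges of colour $i(Q)$, because $y\notin Q^+$. By (9), all but $75\alpha n$ vertices of $Y'$ send at most $0.04n$ edges of colour $i$. Since $0.09n+k\le0.1n$, the claim follows. ∎

For every $j\ne i$, remove from $Y'$ the vertices excluded in Claim 3. This removes at most $100\alpha kn=0.01n$ vertices. The remaining set has minimum colour-$i$ degree at least $0.95n$. For each $j\ne i$, any two of its vertices have at least $0.75n$ common colour-$j$ neighbours outside it.

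It is therefore a cell contained in $X_0$, contrary to the choice of $Q_1,\dots,Q_m$. This proves Theorem 2. ∎
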